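\documentclass[11pt]{amsart}
\usepackage[left=1.3in, right=1.3in]{geometry}
\usepackage{amssymb,amsmath,amsthm,hyperref}
\numberwithin{equation}{section}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lm}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Def}{Definition}[section]
\newtheorem{Rk}{Remark}[section]

\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\R{\mathbb R}
\def\T{\mathbb T}
\def\eps{\varepsilon}
\def\al{\alpha}
\def\id{\mathrm{id}}
\def\Diff{\mathrm{Diff}}
\def\Homeo{\mathrm{Homeo}}
\def\Top{\mathrm{Top}}
\def\OO{\mathrm{O}}
\def\cD{\mathcal D}
\def\cF{\mathcal F}
\def\cH{\mathcal H}
\def\cI{\mathcal I}
\def\cS{\mathcal S}

\title[Minimal translations and exotic smooth structures]{Minimal translations and exotic smooth structures on $\T^d$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study smooth diffeomorphisms that are topologically conjugate to minimal translations of $\T^d$. Fayad and Krikorian asked whether such a diffeomorphism must be a limit of smooth conjugates of the translation, and whether it must be almost reducible. We first show that both answers are negative in every dimension $d\geq 6$, even in the $C^1$ topology: the diffeomorphism need not be smoothly isotopic to the identity. Next, we show that every smooth manifold homeomorphic to $\T^d$, $d\geq 6$, carries such diffeomorphisms, and even free abelian groups of them of any finite rank. The method is an Anosov--Katok scheme that needs no circle action. In its place we use periodic diffeomorphisms of exotic tori that are arbitrarily close to the identity.
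\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{SIntro}

We begin with a periodic diffeomorphism of the torus $\T^7=\R^7/\Z^7$. Let $\Sigma$ generate the group $\Z/28\Z$ of homotopy $7$-spheres, and unwrap the connected sum $\T^7\#\Sigma$ twenty-eight times along the first coordinate. The covering space $\T^7\#28\Sigma$ is diffeomorphic to $\T^7$, so a generator $f_0$ of the deck group is a smooth diffeomorphism of the standard torus (compare \cite[Section 2]{BT}). It is topologically conjugate to the translation
$$x\mapsto x+(1/28,0,\ldots,0).$$
It is not smoothly conjugate to this translation, because its quotient $\T^7\#\Sigma$ is not diffeomorphic to $\T^7$. In fact $f_0$ is not even smoothly isotopic to the identity (Lemma \ref{LmDeck}). In this example the quotient manifold records the difference between the smooth and the topological categories. A minimal map has no such quotient, and our goal is to find out whether the difference persists for minimal maps.

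Here is the general setting. The word smooth always means $C^\infty$. We write $R_\al(x)=x+\al$, both on $\R^d$ and on $\T^d$. The translation $R_\al$ of $\T^d$ is minimal exactly when $\al$ is \emph{nonresonant}, that is, when $1,\al_1,\ldots,\al_d$ are linearly independent over $\Q$.

\begin{Def}
A diffeomorphism $f\in\Diff^\infty(M)$ of a smooth manifold $M$ is a \emph{topological translation} if $f=HR_\al H^{-1}$ for some $\al\in\R^d$ and some homeomorphism $H\colon\T^d\to M$.
\end{Def}

Our results on minimal topological translations are of two kinds. The first concerns their position inside the diffeomorphism group of the standard torus. The second concerns the smooth manifolds that can carry them. Both come from one deformation theorem, which we state last.

\subsection{Approximation and almost reducibility}\label{SSApprox}

Let $\mathcal O^\infty_\al(\T^d)$ be the set of maps $hR_\al h^{-1}$, where $h$ is an orientation-preserving smooth diffeomorphism of $\T^d$. A diffeomorphism $f$ with rotation vector $\al$ is \emph{almost reducible} if $h_nfh_n^{-1}\to R_\al$ in the $C^\infty$ topology for some sequence of such diffeomorphisms $h_n$. In their contribution to the 2018 ICM, Fayad and Krikorian posed the following problem \cite[Question 2]{FK}.

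\medskip
{\bf Question} (Fayad--Krikorian){\bf :} {\it Suppose that $f\in\Diff^\infty(\T^d)$ is topologically conjugate to $R_\al$, with $\al$ nonresonant. Does $f$ lie in the $C^\infty$ closure of $\mathcal O^\infty_\al(\T^d)$? Is $f$ almost reducible?}
\medskip

On the circle both answers are positive. If $\al$ is Diophantine, the conjugacy itself is smooth, by the theorem of Herman and Yoccoz \cite{H,Y1}. For every irrational $\al$, the first statement was proved by Yoccoz \cite{Y2}, and the second by Avila and Krikorian (see \cite[Section 2]{FK}).

Less is known for $d\geq 2$. The KAM method gives a smooth conjugacy when $\al$ is Diophantine and $f$ is close enough to $R_\al$; see \cite{FK,Ka}. If one assumes only that the rotation set of $f$ is $\{\al\}$, then projective actions of $\mathrm{SL}(2,\R)$ cocycles give counterexamples on $\T^2$ \cite[Section 2]{FK}, and this is why the question assumes a topological conjugacy. The method of Anosov and Katok \cite{AK} yields minimal topological translations that are not smoothly linearizable, but these are limits of smooth conjugates of translations by construction. We are not aware of a published answer to either part of the question for any $d\geq 2$.

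Our main result is the following.

\begin{Thm}\label{ThmMain}
Let $d\geq 6$. For a dense set of nonresonant $\al\in\T^d$, there exists $f\in\Diff^\infty(\T^d)$ such that
\begin{enumerate}
\item $f=HR_\al H^{-1}$ for a homeomorphism $H$ of $\T^d$ homotopic to the identity;
\item $f$ is not smoothly isotopic to the identity.
\end{enumerate}
\end{Thm}

\begin{Cor}\label{CorFK}
Both parts of the question of Fayad and Krikorian have a negative answer in every dimension $d\geq 6$. More precisely, let $f$ be as in Theorem \ref{ThmMain}. Then $f$ is not a $C^1$ limit of $C^1$ conjugates of translations, and no translation is a $C^1$ limit of $C^1$ conjugates of $f$.
\end{Cor}

\begin{Rk}
The map $f$ is joined to the identity by the homeomorphisms $HR_{t\al}H^{-1}$, $0\leq t\leq 1$. It is classical that high-dimensional tori have nontrivial smooth isotopy classes that are topologically trivial; see \cite{Ha,BKKT}. The content of Theorem \ref{ThmMain} is that such a class can contain a map with the topological dynamics of a minimal translation.
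\end{Rk}

\subsection{Exotic tori}\label{SSExotic}

An \emph{exotic torus} is a smooth manifold that is homeomorphic but not diffeomorphic to $\T^d$. Exotic tori exist in every dimension $d\geq 5$ \cite{HS}, \cite[Section 15A]{W}.

Hyperbolic dynamics on these manifolds goes back to Farrell and Jones, who constructed expanding maps \cite{FJ1} and Anosov diffeomorphisms \cite{FJ2} on exotic tori of the form $\T^d\#\Sigma$. Farrell and Gogolev \cite{FG} constructed expanding maps on tori that are not even PL standard. In higher rank such examples disappear: Rodriguez Hertz and Wang \cite{RW} showed that an Anosov $\Z^\ell$ action without rank one factors forces the smooth structure to be standard. For translations, there is no restriction on the smooth structure in any rank.

\begin{Thm}\label{ThmExotic}
Let $M$ be a smooth manifold homeomorphic to $\T^d$, $d\geq 6$. Then every neighborhood of the identity in $\Diff^\infty(M)$ contains a minimal topological translation. Moreover, for every $\ell\geq 1$ there is a smooth $\Z^\ell$ action on $M$ that is topologically conjugate to an action by translations, and in which every nonzero element acts minimally.
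\end{Thm}

\subsection{Deformation of periodic maps}\label{SSDeform}

The two theorems above are consequences of the next one.

\begin{Thm}\label{ThmDeform}
Let $M$ be a smooth manifold of dimension $d\geq 6$ and let $H_0\colon\T^d\to M$ be a homeomorphism. Suppose that $a^1,\ldots,a^\ell\in\Q^d$ and that the maps $f_0^i=H_0R_{a^i}H_0^{-1}$ are smooth diffeomorphisms. Then there exist a homeomorphism $H\colon\T^d\to M$ and vectors $\al^1,\ldots,\al^\ell\in\R^d$ such that
\begin{enumerate}
\item the maps $f^i=HR_{\al^i}H^{-1}$ are smooth diffeomorphisms of $M$;
\item the number $1$ and the $\ell d$ coordinates of $\al^1,\ldots,\al^\ell$ are linearly independent over $\Q$.
\end{enumerate}
One can take $H$ arbitrarily $C^0$ close to $H_0$, each $\al^i$ arbitrarily close to $a^i$, and each $f^i$ arbitrarily $C^\infty$ close to $f^i_0$.
\end{Thm}

We briefly describe the difficulty. The scheme of Anosov and Katok \cite{AK}, like its topological version by Fathi and Herman \cite{FH}, passes from one periodic map to the next by moving along a smooth circle action that commutes with it. Such an action need not exist here. For instance, Assadi and Burghelea \cite{AB} showed that $\T^d\#\Sigma$ has no nontrivial smooth circle action when $\Sigma$ is exotic.

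We prove that every exotic torus of dimension at least $6$ nevertheless has nontrivial periodic diffeomorphisms that are $C^\infty$ close to the identity and are conjugate to translations by $C^0$ small homeomorphisms (Proposition \ref{PropPeriodic}). To find them, we fiber the manifold over the circle, with a gluing map that has finite order up to smooth isotopy. We then move slowly around the base and cancel the accumulated gluing maps on the way. The cancellation is a variant of the plugin construction of Berger, Gourmelon and Helfter \cite{BGH}, and it yields conjugacies at bounded distance from the identity. Passing to a large self-covering, as in the constructions of expanding maps in \cite{FJ1,FG}, makes this distance small.

The construction gives no control on the arithmetic of $\al$, and the smoothing theory that we use requires a fiber of dimension at least $5$. Thus the following problems are not addressed here.

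\medskip
{\bf Question:} {\it Can the vector $\al$ in Theorem \ref{ThmMain} be prescribed? For $2\leq d\leq 5$, is every minimal topological translation of $\T^d$ a limit of smooth conjugates of translations?}
\medskip

Section \ref{SPrelim} collects the facts that we need from smoothing theory. Section \ref{SMonodromy} contains the cancellation procedure, and Section \ref{SPeriodic} uses it to construct periodic maps close to the identity. The results stated above are deduced in Section \ref{SProofs}. Two approximation lemmas for loops of diffeomorphisms are proved in Appendix \ref{AppLoops}.

\section{Preliminaries: smooth structures on tori}\label{SPrelim}

In this section, we quote the results of Kirby and Siebenmann on which we rely. We then draw two consequences for tori, one about self-coverings and one about fibrations over the circle.

It is convenient to work on the universal cover. Let $\Lambda\subset\R^d$ be a lattice.

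\begin{Def}\label{DefSmoothing}
\begin{enumerate}
\item A \emph{$\Lambda$-smoothing} is a smooth structure $\cS$ on the topological manifold $\R^d$ for which the translations $R_\lambda$, $\lambda\in\Lambda$, are diffeomorphisms. Equivalently, it is a smooth structure on $\R^d/\Lambda$.
\item $\cH(\Lambda)$ is the group of homeomorphisms of $\R^d$ that commute with these translations, with the $C^0$ topology. For $g\in\cH(\Lambda)$ we put $\|g\|=\sup_x|g(x)-x|$.
\item $\cD(\cS,\Lambda)$ is the group of elements of $\cH(\Lambda)$ that are diffeomorphisms for $\cS$, with the topology of $C^\infty$ convergence on compact subsets of $(\R^d,\cS)$.
\end{enumerate}
\end{Def}

Note that $\|g\|$ is finite, that $\|g^{-1}\|=\|g\|$, and that $\|gg'\|\leq\|g\|+\|g'\|$.

\subsection{Smoothing theory}

Two smooth structures on a closed topological manifold $X$ are \emph{concordant} if some smooth structure on $[0,1]\times X$ induces them on the two ends.

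\begin{Thm}[\cite{KS}]\label{ThmKS}
Let $X$ be a closed topological manifold of dimension at least $5$.
\begin{enumerate}
\item \emph{(Essay I, Theorem 4.1.)} Let $\Gamma$ be a smooth structure on $[0,1]\times X$ that induces $\cF$ on $\{0\}\times X$, and let $\eps>0$. There is an isotopy of homeomorphisms of $[0,1]\times X$, fixing $\{0\}\times X$ and moving every point by less than $\eps$, from the identity to a diffeomorphism
$$[0,1]\times(X,\cF)\to([0,1]\times X,\Gamma).$$
In particular, two concordant structures on $X$ are related by a diffeomorphism that is joined to the identity by an arbitrarily small topological isotopy.
\item \emph{(Essay I, Section 5, the local product structure theorem.)} Every smooth structure on $\T^1\times X$ is concordant to one that, near $\{0\}\times X$, is the product of the standard structure on an interval with a smooth structure on $X$.
\item \emph{(Essay IV, Theorem 10.1; see also \cite[Section 3]{BT}.)} For $d\geq 5$, concordance classes of smooth structures on $\T^d$ correspond bijectively to elements of $[\T^d,\Top/\OO]$. The standard structure corresponds to $0$, and lifting a structure through a linear self-covering $E$ corresponds to $E^*$. The space $\Top/\OO$ is a connected infinite loop space with finite homotopy groups.
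\item \emph{(Essay V; see also \cite{BL}.)} Let $F$ be a closed smooth manifold of dimension $k\geq 5$. The homotopy fiber $\Homeo(F)/\Diff(F)$ of $B\Diff(F)\to B\Homeo(F)$ is weakly equivalent to a union of components of the space of sections of a bundle over $F$ with fiber $\Top(k)/\OO(k)$. The homotopy groups of this fiber are finite in degrees at most $k+1$.
\end{enumerate}
\end{Thm}

\subsection{Self-coverings}

Let $E_n(x)=nx$. If $\cS$ is a $\Z^d$-smoothing, so is its pull-back $E_n^*\cS$.

\begin{Lm}\label{LmCover}
Let $d\geq 5$ and let $\cS$ be a $\Z^d$-smoothing. As smooth structures on $\T^d$,
\begin{enumerate}
\item $E_n^*\cS$ is concordant to $\cS$ for infinitely many $n\geq 1$;
\item $E_n^*\cS$ is concordant to the standard structure for some $n\geq 1$.
\end{enumerate}
\end{Lm}

\begin{proof}
We use Theorem \ref{ThmKS}(3). By the Atiyah--Hirzebruch spectral sequence, the abelian group $[\T^d,\Top/\OO]$ has a natural filtration whose successive quotients are subquotients of $H^i(\T^d;\pi_i(\Top/\OO))$, $1\leq i\leq d$. Hence the group is finite, say of order $N$, and $E_n^*$ acts on the $i$th quotient as multiplication by $n^i$. If $n>1$ is prime to $N$, then $E_n^*$ is an automorphism, so $E_{n^j}^*$ is the identity for infinitely many $j$. On the other hand, $E_N^*$ is zero on every quotient, so $E_{N^d}^*=0$.
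\end{proof}

\subsection{Fibrations over the circle}

From now on we write $d=k+1$ and $\R^d=\R\times\R^k$, and we put $\tau_\eta(x,y)=(x+\eta,y)$.

\begin{Lm}\label{LmFiber}
Let $d\geq 6$ and let $\cS$ be a $\Z^d$-smoothing. Then there exist a $\Z^k$-smoothing $\cF$, an element $\phi\in\cD(\cF,\Z^k)$ and a diffeomorphism $\Theta\colon\R\times(\R^k,\cF)\to(\R^d,\cS)$ such that
\begin{enumerate}
\item $\Theta$ commutes with the translations in $\{0\}\times\Z^k$, and $\Theta D=\tau_1\Theta$, where
$$D(x,y)=(x+1,\phi(y));$$
\item $\phi$ is joined to the identity by a path in $\cH(\Z^k)$;
\item for some $p\geq 1$, the power $\phi^p$ is joined to the identity by a path in $\cD(\cF,\Z^k)$.
\end{enumerate}
\end{Lm}

\begin{proof}
The conclusion is unchanged if we transport $\cS$ by an element of $\cH(\Z^d)$. By Theorem \ref{ThmKS}(1) and (2), we may therefore assume that the structure on $\T^1\times\T^k$ is a product near $\{0\}\times\T^k$, with second factor $F=(\T^k,\cF)$. Cutting along this hypersurface gives a smooth structure $\Gamma$ on $[0,1]\times\T^k$ that is the product with $\cF$ near both ends.

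Theorem \ref{ThmKS}(1) gives a topological isotopy from the identity to a diffeomorphism $[0,1]\times F\to([0,1]\times\T^k,\Gamma)$ that fixes $\{0\}\times\T^k$. By the uniqueness of smooth collars, after a further isotopy that fixes the boundary, this diffeomorphism is a product near each end. Lift the whole isotopy to $[0,1]\times\R^k$, starting at the identity. Its endpoint $\Theta$ commutes with $\Z^k$, is the identity near $x=0$, and has the form $(x,y)\mapsto(x,\phi^{-1}(y))$ near $x=1$, with $\phi\in\cD(\cF,\Z^k)$. The rule $\Theta D=\tau_1\Theta$ thus extends it to a diffeomorphism satisfying (1). Restricting the isotopy to $x=1$ gives (2).

For (3), consider the section space in Theorem \ref{ThmKS}(4), and build $F$ one cell at a time. Attaching a cell of dimension $j\leq k$ gives a restriction fibration of section spaces, whose nonempty fibers are equivalent to $\Omega^j(\Top(k)/\OO(k))$. These have finite fundamental groups. By induction, $\pi_1(\Homeo(F)/\Diff(F))$ is finite. This group is the set of components of the space of pairs consisting of a diffeomorphism of $F$ and a path of homeomorphisms from the identity to it. Such a path lifts uniquely to a path in $\cH(\Z^k)$ starting at the identity. Taking the endpoint of the lift, we obtain a map from this finite set onto the kernel of
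$$\pi_0\,\cD(\cF,\Z^k)\to\pi_0\,\cH(\Z^k).$$
By (2), the class of $\phi$ lies in this kernel, so it has finite order.
\end{proof}

\section{Slow translations with prescribed monodromy}\label{SMonodromy}

In this section, we show that an arbitrarily small perturbation of a slow translation $\tau_\eta$ can have any prescribed null-homotopic effect on the fibers. The effect is allowed to depend on the position of the orbit modulo $\eta$.

Fix a $\Z^k$-smoothing $\cF$. We give $\R^k$ this smooth structure, and we write $F=(\T^k,\cF)$ and $G=\cD(\cF,\Z^k)$. A \emph{loop} is a map $P\colon\R/\Z\to G$ such that $(\theta,y)\mapsto P(\theta)(y)$ is smooth. Loops form a topological group under pointwise composition, with the $C^\infty$ topology. A loop is \emph{null-homotopic} if it is freely homotopic to the constant loop $\id$. As usual, paths and homotopies in $G$ may be taken to be smooth.

\begin{Def}\label{DefRealize}
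A \emph{fibered map} is a diffeomorphism of $\R\times\R^k$ of the form $h(x,y)=(\bar h(x),h_x(y))$, with $\bar h$ increasing and $h_x\in G$. It \emph{realizes} the loop $P$ on the interval $J=[a,b]$ at step $\eta>0$ if
$$h(x,y)=(x,y)\ \text{ for } x\leq a,\qquad h(x,y)=(x,P(x/\eta)(y))\ \text{ for } x\geq b.$$
\end{Def}

In this situation $h\tau_\eta h^{-1}$ agrees with $\tau_\eta$ for $x\leq a-\eta$ and for $x\geq b$. The loop $P$ measures its total effect on the orbits that cross $J$; this is the invariant used by Mather in \cite{M}.

\begin{Prop}\label{PropMonodromy}
Let $P$ be a null-homotopic loop. There exist a constant $K$ and, for every sufficiently small $\eta>0$, a fibered map $h^\eta$, such that
\begin{enumerate}
\item $h^\eta$ realizes $P$ on $[\frac14,\frac34]$ at step $\eta$;
\item $\|h^\eta_x\|\leq K$ for all $x$ and $\eta$;
\item $h^\eta\tau_\eta(h^\eta)^{-1}\to\id$ in the $C^\infty$ topology on compact sets, as $\eta\to0$.
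\end{enumerate}
\end{Prop}

The outline of the proof is that of \cite{BGH}: we concatenate perturbations, pass to a closure, and generate a Lie algebra. We give all the details, since we need every small step $\eta$ as well as the bound (2).

\subsection{Loops supported in a ball}

By a \emph{ball} $B\subset F$ we mean the image of the open unit ball under a smooth embedding of the standard $\R^k$. A diffeomorphism of $F$ supported in $\bar B$ has a unique lift that is the identity outside the preimage of $B$, and we identify it with this lift. These lifts form a subgroup $G_B$ of $G$. They preserve each component of the preimage of $\bar B$, so there is a constant $K_B$ with
\begin{equation}\label{EqBall}
\|g\|\leq K_B\qquad\text{for all } g\in G_B.
\end{equation}
Let $G_B^0$ consist of the elements that are joined to the identity by a smooth isotopy with compact support in $B$. A \emph{$B$-loop} is a loop that is joined to the constant loop $\id$ by a smooth homotopy with compact support in $B$.

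\begin{Lm}\label{LmHalf}
There exist a nonzero vector field $X$ with compact support in $B$ and an element $\kappa\in G_B^0$ such that $\kappa_*X=\frac12X$.
\end{Lm}

\begin{proof}
On the line, the time-one map of $-(\log2)\,w\partial_w$ is $w\mapsto w/2$, and it sends $\partial_w$ to $\frac12\partial_w$. Substitute $w=\sinh(\sinh v)$ and $v=\tan u$, with $|u|<\pi/2$. The fields $\partial_w$ and $-(\log2)\,w\partial_w$ become $\xi(u)\partial_u$ and $\zeta(u)\partial_u$, where
$$\xi=\frac{\cos^2u}{\cosh v\,\cosh(\sinh v)},\qquad \zeta=-(\log 2)\,\frac{\cos^2u\,\tanh(\sinh v)}{\cosh v}.$$
Both are Schwartz functions of $v$, so they extend by zero to smooth functions of $u\in\R$. Choose coordinates $(u,z)\in[-2,2]\times[-2,2]^{k-1}$ on a box in $B$, and bump functions $\chi\neq0$ and $\chi_1$ of $z$, with $\chi_1=1$ on the support of $\chi$. Take $X=\chi(z)\xi(u)\partial_u$, and let $\kappa$ be the time-one map of $\chi_1(z)\zeta(u)\partial_u$.
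\end{proof}

We fix such an $X$ for each ball. An \emph{elementary loop} in $B$ is a loop
$$\theta\mapsto c\,\exp(u(\theta)X)\,c^{-1},\qquad c\in G_B^0,\quad u\in C^\infty(\R/\Z,\R),$$
where $\exp$ denotes the time-one map. The next two lemmas are proved in Appendix \ref{AppLoops}.

\begin{Lm}\label{LmFrag}
Every null-homotopic loop is a finite product $P_s\cdots P_1$, where each $P_i$ is a $B_i$-loop for some ball $B_i$.
\end{Lm}

\begin{Lm}\label{LmDense}
Every $B$-loop is a $C^\infty$ limit of finite products of elementary loops in $B$.
\end{Lm}

\subsection{The cost of a loop}

Embed $F$ in a Euclidean space. A fibered map $\sigma$ induces a diffeomorphism of $\R\times F$. We let $d_r(\sigma)$ be the supremum over $\R\times F$ of the norms of the derivatives of $\sigma-\id$ of orders $0,\ldots,r$.

Fix a ball $B$. For a loop $P$ with values in $G_B$ and a nondegenerate compact interval $J$, define
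$$e_r(P,J)=\limsup_{\eta\to0}\ \inf_h\ d_r(h\tau_\eta h^{-1})\in[0,\infty].$$
The infimum is over all fibered maps $h$ that realize $P$ on $J$ at step $\eta$ and satisfy $h_x\in G_B$ for every $x$.

\begin{Lm}\label{LmCost}
The function $e_r$ has the following properties.
\begin{enumerate}
\item If $J_1,J_2\subset J$ are disjoint and $J_1$ lies to the left of $J_2$, then
$$e_r(P_2P_1,J)\leq\max\{e_r(P_1,J_1),\,e_r(P_2,J_2)\}.$$
\item If $P$ is a constant loop with value in $G_B^0$, then $e_r(P,J)=0$.
\item For fixed $r$ and $J$, we have $e_r(P,J)\to0$ as $P\to\id$.
\end{enumerate}
\end{Lm}

\begin{proof}
(1) Write $J_i=[a_i,b_i]$ and take $\eta<a_2-b_1$. Let $h_i$ realize $P_i$ on $J_i$ at step $\eta$, and put $\sigma_i=h_i\tau_\eta h_i^{-1}$. Then $h=h_2h_1$ realizes $P_2P_1$ on $J$, and $h\tau_\eta h^{-1}=h_2\sigma_1h_2^{-1}$. The map $\sigma_1$ sends $\{x\leq b_1\}$ into $\{x\leq a_2\}$, where $h_2$ is the identity. On $\{x\geq b_1\}$, which $h_2$ preserves, we have $\sigma_1=\tau_\eta$. Therefore
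\begin{equation}\label{EqConcat}
h\tau_\eta h^{-1}=\sigma_1\ \text{ on }\{x\leq b_1\},\qquad h\tau_\eta h^{-1}=\sigma_2\ \text{ on }\{x\geq b_1\},
\end{equation}
and the inequality follows.

(2) Choose a smooth path $c_x$ in $G_B$ that equals $\id$ to the left of $J$ and equals $P$ to the right of $J$, and let $h(x,y)=(x,c_x(y))$. Then $h\tau_\eta h^{-1}(x,y)=(x+\eta,c_{x+\eta}c_x^{-1}(y))$, which tends to the identity with $\eta$.

(3) We first change the base map so that, on part of $J$, its step is a small number $\omega$ independent of $\eta$. The loop is then inserted on that part.

Write $J=[a,b]$. Fix smooth functions $\beta_1,\beta_2\colon\R\to[0,1]$ with disjoint supports in $(a,b)$, each equal to $1$ on some nondegenerate interval. Let $I$ be such an interval for $\beta_1$. Fix also a smooth function $\lambda\colon\R\to[0,1]$ that is $0$ to the left of the middle third of $I$ and $1$ to its right. For $0<\eta<\omega<|I|/3$ and $0\leq s<1$, consider the vector field on $\R$ given by
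$$v=\eta+(\omega-\eta)\beta_1-s\eta\beta_2.$$
It satisfies $0<v\leq\omega$. The integral $\int_Jdx/v$ is less than $|J|/\eta$ at $s=0$, and it tends to infinity as $s\to1$. Choose $s$ so that it equals $|J|/\eta$. Then
$$\vartheta(x)=\frac a\eta+\int_a^x\frac{dt}{v(t)}$$
is a diffeomorphism of $\R$ that equals $x/\eta$ outside $J$. The time-one map $\psi$ of $v$ satisfies $\vartheta\circ\psi=\vartheta+1$. The $C^r$ norm of $v$, and hence that of $\psi-\id$, is at most $C\omega$, where $C$ depends only on $r$, $\beta_1$ and $\beta_2$. Given $\eps>0$, we fix $\omega$ with $C\omega<\eps/2$.

If $P$ is $C^1$ close to $\id$, then in the chart defining $B$ the formula
$$P_t(\theta)=(1-t)\,\id+t\,P(\theta),\qquad 0\leq t\leq1,$$
defines elements of $G_B$. Put $\bar h(x)=\vartheta^{-1}(x/\eta)$ and
$$h(x,y)=\bigl(\bar h(x),\,P_{\lambda(\bar h(x))}(x/\eta)(y)\bigr).$$
This map realizes $P$ on $J$ at step $\eta$. Since $P_t$ has period $1$,
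$$h\tau_\eta h^{-1}(x,y)=\Bigl(\psi(x),\ P_{\lambda(\psi(x))}(\vartheta(x))\,P_{\lambda(x)}(\vartheta(x))^{-1}(y)\Bigr).$$
The fiber map is the identity unless $[x,\psi(x)]$ meets the middle third of $I$. In that case $[x,\psi(x)]$ lies in the interior of $I$, so locally $\psi(x)=x+\omega$ and $\vartheta(x)=x/\omega+\theta_0$. Only the constant $\theta_0$ depends on $\eta$. As $\omega$ is fixed, the fiber component tends to the identity in $C^r$ when $P\to\id$, uniformly in $\eta<\omega$. Thus $e_r(P,J)\leq\eps$ for all $P$ close enough to $\id$.
\end{proof}

\subsection{Proof of Proposition \ref{PropMonodromy}}

We first treat a single ball $B$.

\medskip
{\bf Claim:} {\it If $P$ is a $B$-loop, then $e_r(P,J)=0$ for all $r$ and $J$.}

\begin{proof}[Proof of the Claim]
Let $W=c\exp(uX)c^{-1}$ be an elementary loop. By Lemma \ref{LmHalf}, for every $j\geq0$,
$$W=c_j\,\exp(2^{-j}uX)\,c_j^{-1},\qquad c_j=c\kappa^{-j}\in G_B^0.$$
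Choose three disjoint subintervals of $J$, and call the middle one $J'$. Parts (1) and (2) of Lemma \ref{LmCost} give $e_r(W,J)\leq e_r(\exp(2^{-j}uX),J')$. By part (3), the right side tends to $0$ as $j\to\infty$. Hence $e_r(W,J)=0$ for all $r$ and $J$. By part (1), the same is true when $W$ is a finite product of elementary loops.

Now let $P$ be a $B$-loop, and let $J''$ be the right third of $J$. For any such product $W$, we write $P=(PW^{-1})W$ and obtain $e_r(P,J)\leq e_r(PW^{-1},J'')$. By Lemma \ref{LmDense} we may let $W\to P$, and part (3) finishes the proof.
\end{proof}

Given a null-homotopic loop $P$, write $P=P_s\cdots P_1$ as in Lemma \ref{LmFrag}. Choose disjoint intervals $J_1,\ldots,J_s\subset[\frac14,\frac34]$, ordered from left to right. By the Claim and a diagonal argument in $r$, for all small $\eta$ there are fibered maps $h_i^\eta$, with fiber maps in $G_{B_i}$, that realize $P_i$ on $J_i$ at step $\eta$ and satisfy
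$$d_r\bigl(h_i^\eta\tau_\eta(h_i^\eta)^{-1}\bigr)\to0\quad\text{as }\eta\to0,\quad\text{for every } r.$$
Let $h^\eta=h_s^\eta\cdots h_1^\eta$. Then (1) holds, and (2) holds with $K=\sum_iK_{B_i}$ by \eqref{EqBall}. The identity \eqref{EqConcat} is valid for arbitrary fibered maps, so $h^\eta\tau_\eta(h^\eta)^{-1}$ tends to the identity on $\R\times F$ in every $d_r$. Its fiber maps depend continuously on $x$ and equal $\id$ for $x\geq\frac34$. Hence they are the lifts close to the identity, and the convergence also holds on $\R\times\R^k$. This proves (3). \qed

\section{Periodic diffeomorphisms close to the identity}\label{SPeriodic}

In this section, we combine the fibration of Lemma \ref{LmFiber} with Proposition \ref{PropMonodromy}. The result is our substitute for a smooth circle action.

\begin{Prop}\label{PropPeriodic}
Let $d\geq 6$, let $\Lambda\subset\R^d$ be a lattice, and let $\cS$ be a $\Lambda$-smoothing. Given $e\in\Lambda\setminus\{0\}$ and $\eps>0$, there exist homeomorphisms $g_j\in\cH(\Lambda)$ and positive rational numbers $t_j\to0$ such that
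\begin{enumerate}
\item $\|g_j\|<\eps$ for all $j$;
\item the maps $g_jR_{t_je}g_j^{-1}$ belong to $\cD(\cS,\Lambda)$ and converge to the identity in this group.
\end{enumerate}
\end{Prop}

\begin{proof}
We may assume that $e$ is primitive. After a linear change of coordinates, $\Lambda=\Z^d$ and $R_{te}=\tau_t$. Take $\cF$, $\phi$, $D$, $\Theta$ and $p$ from Lemma \ref{LmFiber}, and let $G=\cD(\cF,\Z^k)$ as before. Put $m=p^2$.

\medskip
{\bf Step 1: the loop to be realized.}

We first join $\id$ to $\phi^{-m}$ by a path that commutes with $\phi$ up to homotopy. Let $G_0$ be the identity component of $G$, and let $\tilde G_0$ be its universal covering group. The kernel of $\tilde G_0\to G_0$ is central. Conjugation by $\phi$ lifts to an automorphism $\Phi$ of $\tilde G_0$.

Choose a lift $\gamma\in\tilde G_0$ of $\phi^p$. Both $\Phi^p$ and conjugation by $\gamma$ lift conjugation by $\phi^p$, so they coincide, and $\Phi^p(\gamma)=\gamma$. The elements $\Phi^i(\gamma)$ all lie over $\phi^p$, so they differ by central elements and commute with each other. It follows that the product
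$$\gamma\,\Phi(\gamma)\cdots\Phi^{p-1}(\gamma),$$
which lies over $\phi^m$, is fixed by $\Phi$. Represent its inverse by a smooth path $A\colon[0,1]\to G$ from $\id$ to $\phi^{-m}$ that is constant near both endpoints. Then $\phi A\phi^{-1}$ is homotopic to $A$ with fixed endpoints.

Extend $A$ smoothly to $\R$ by $A(\theta+1)=A(\theta)\phi^{-m}$. For every $s$, the map $\theta\mapsto A(\theta+s)\,\phi\,A(\theta)^{-1}$ has period $1$, so it is a loop. For $s=0$ it equals $A\cdot(\phi A\phi^{-1})^{-1}\cdot\phi$, which is homotopic to the constant loop $\phi$. Define
\begin{equation}\label{EqLoop}
W(\theta)=A\bigl(\theta+\tfrac1m\bigr)\,\phi\,A(\theta)^{-1},\qquad P(\theta)=\phi\,W\bigl(\theta-\tfrac1m\bigr)^{-1}.
\end{equation}
Then $W$ is homotopic to the constant loop $\phi$, and so $P$ is null-homotopic. Let $K$ and $h^\eta$ be given by Proposition \ref{PropMonodromy} for this loop.

\medskip
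{\bf Step 2: a topological change of coordinates.}

By Lemma \ref{LmFiber}(2), there is a path $T\colon[0,1]\to\cH(\Z^k)$ from $\id$ to $\phi$. Extend it continuously to $\R$ by $T(s+1)=\phi\,T(s)$, and put $C(s)=A(s/m)\,T(s)$. Then
\begin{equation}\label{EqC}
C(s+m)=C(s),\qquad C(s+1)=W(s/m)\,C(s).
\end{equation}
In particular, $\|C(s)\|$ is bounded.

For a large integer $j$, set
$$Q=mj+1,\qquad \eta=\eta_j=m/Q,\qquad\text{so that}\quad 1/\eta=j+1/m.$$
Consider the homeomorphism $\hat C(x,y)=(x,C(Qx)(y))$. By the first identity in \eqref{EqC}, it commutes with $\tau_\eta$. Since $Q\equiv1$ modulo $m$, the two identities together give
$$D'(x,y):=\hat C\tau_1\hat C^{-1}(x,y)=\bigl(x+1,\,W(x/\eta)(y)\bigr).$$
Thus $D'$ is a smooth diffeomorphism of $\R\times(\R^k,\cF)$, and it commutes with $\tau_\eta$.

\medskip
{\bf Step 3: closing up around the circle.}

For $|x|\leq\frac14$ we have $h^\eta(x,y)=(x,y)$, and by \eqref{EqLoop},
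$$h^\eta D'(x,y)=\bigl(x+1,\,P(x/\eta+j+1/m)\,W(x/\eta)(y)\bigr)=(x+1,\phi(y))=Dh^\eta(x,y).$$
Hence the formulas
$$h=D^i\,h^\eta\,(D')^{-i}\quad\text{on }\{i-\tfrac14\leq x\leq i+\tfrac54\},\qquad i\in\Z,$$
agree on the overlaps. They define a fibered map $h$ that preserves the strip $\{0\leq x\leq1\}$ and satisfies $hD'=Dh$.

The diffeomorphism $\sigma_j=h\tau_\eta h^{-1}$ commutes with $D$, because $\tau_\eta$ commutes with $D'$. When $\eta<\frac18$, it agrees with $h^\eta\tau_\eta(h^\eta)^{-1}$ near the strip $\{0\leq x\leq1\}$. Since $D$ does not depend on $j$, Proposition \ref{PropMonodromy}(3) shows that $\sigma_j\to\id$ in the $C^\infty$ topology on compact sets.

Now let $\tilde g_j=\Theta\,h\,\hat C$. This homeomorphism commutes with $\{0\}\times\Z^k$, and
$$\tilde g_j\tau_1=\Theta hD'\hat C=\Theta Dh\hat C=\tau_1\tilde g_j.$$
So $\tilde g_j\in\cH(\Z^d)$. Moreover,
\begin{equation}\label{EqBoundedConj}
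\tilde g_j\,\tau_{\eta_j}\,\tilde g_j^{-1}=\Theta\sigma_j\Theta^{-1}\longrightarrow\id\quad\text{in }\cD(\cS,\Z^d).
\end{equation}
To estimate $\|\tilde g_j\|$ it suffices to look at the strip $\{0\leq x\leq1\}$, which is preserved by $\hat C$ and by $h$. We obtain
$$\|\tilde g_j\|\leq K':=\max_s\|C(s)\|+(1+K)+\sup_{z\in[0,1]\times\R^k}|\Theta(z)-z|.$$
The constant $K'$ is finite and independent of $j$.

\medskip
{\bf Step 4: from bounded to small conjugacies.}

By Lemma \ref{LmCover}(1), choose $n$ such that $K'/n<\eps/2$ and $E_n^*\cS$ is concordant to $\cS$. Lifting the small isotopy of Theorem \ref{ThmKS}(1), we get $\Psi\in\cH(\Z^d)$ with $\|\Psi\|<\eps/2$ that is a diffeomorphism from $(\R^d,E_n^*\cS)$ to $(\R^d,\cS)$. Then $\Xi=\Psi E_n^{-1}$ is a diffeomorphism of $(\R^d,\cS)$ to itself, independent of $j$. Put
$$g_j=\Psi\,E_n^{-1}\tilde g_jE_n,\qquad t_j=\eta_j/n.$$
Then $g_j\in\cH(\Z^d)$ and $\|g_j\|\leq\|\Psi\|+K'/n<\eps$. Finally,
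$$g_j\,\tau_{t_j}\,g_j^{-1}=\Xi\,\bigl(\tilde g_j\tau_{\eta_j}\tilde g_j^{-1}\bigr)\,\Xi^{-1}.$$
The left side lies in $\cH(\Z^d)$. By \eqref{EqBoundedConj}, the right side is a diffeomorphism for $\cS$ and tends to the identity in the $C^\infty$ topology on compact sets.
\end{proof}

\section{Proofs of the main results}\label{SProofs}

In this section, we iterate Proposition \ref{PropPeriodic} to obtain Theorem \ref{ThmDeform}. The other results follow by choosing suitable initial maps.

\subsection{Proof of Theorem \ref{ThmDeform}}

Fix a complete metric on $\Diff^\infty(M)$ that defines its topology. On the space of homeomorphisms $\T^d\to M$ we use the complete metric $d_{C^0}(H,H')+d_{C^0}(H^{-1},H'^{-1})$. Enumerate the nonconstant affine functions with integer coefficients on $(\R^d)^\ell$ as $L_0,L_1,\ldots$. Let $\delta_0>0$ be arbitrary, and put $a_0=(a^1,\ldots,a^\ell)$.

We construct homeomorphisms $H_n\colon\T^d\to M$, rational vectors $a_n=(a_n^1,\ldots,a_n^\ell)$ and numbers $\delta_n>0$ such that
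\begin{enumerate}
\item[(a)] the maps $f_n^i=H_nR_{a_n^i}H_n^{-1}$ are smooth diffeomorphisms of $M$;
\item[(b)] $H_{n+1}$, $a_{n+1}$ and $f_{n+1}^i$ are within $\delta_n$ of $H_n$, $a_n$ and $f_n^i$, respectively;
\item[(c)] $\delta_{n+1}\leq\delta_n/2$, and $L_n$ has no zero in the closed ball of radius $2\delta_{n+1}$ about $a_{n+1}$.
\end{enumerate}

Suppose that $H_n$, $a_n$ and $\delta_n$ are given. Pull the smooth structure of $M$ back to $\T^d$ by $H_n$, and then to $\R^d$. By (a), the resulting structure $\cS_n$ is a $\Lambda_n$-smoothing, where
$$\Lambda_n=\Z^d+\Z a_n^1+\cdots+\Z a_n^\ell.$$
This group is a lattice because $a_n$ is rational. Choose an index $i$ and a standard basis vector $e\in\Z^d$ such that $L_n$ depends on the $e$-coordinate of its $i$th argument. Elements of $\cH(\Lambda_n)$ descend to $\T^d$, and we use the same letters for the induced maps. Since $H_n$ is uniformly continuous, there is $\eps>0$ such that $H_ng$ is within $\delta_n$ of $H_n$ whenever $g\in\cH(\Lambda_n)$ and $\|g\|<\eps$.

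Apply Proposition \ref{PropPeriodic} to $\Lambda_n$, $\cS_n$, $e$ and $\eps$. For an index $j$ to be chosen, set
$$H_{n+1}=H_ng_j,\qquad a_{n+1}^i=a_n^i+t_je,\qquad a_{n+1}^{i'}=a_n^{i'}\ \text{ for } i'\neq i.$$
The map $g_j$ commutes with all the translations $R_{a_n^1},\ldots,R_{a_n^\ell}$. Therefore $f_{n+1}^{i'}=f_n^{i'}$ for $i'\neq i$, and
$$f_{n+1}^i=f_n^i\circ H_n\bigl(g_jR_{t_je}g_j^{-1}\bigr)H_n^{-1}.$$
By the definition of $\cS_n$, the second factor is a smooth diffeomorphism of $M$ that tends to the identity as $j\to\infty$. So (a) holds at stage $n+1$, and (b) holds when $j$ is large. The value $L_n(a_{n+1})$ is a nonconstant affine function of $t_j$. As $t_j>0$ and $t_j\to0$, this value is nonzero for large $j$. Fix such a $j$, and then choose $\delta_{n+1}$ as in (c). This completes the induction.

By (b) and (c), the sequences $H_n$, $a_n$ and $f_n^i$ are Cauchy. Their limits are a homeomorphism $H$, a vector $(\al^1,\ldots,\al^\ell)$ and smooth diffeomorphisms $f^i$, all within $2\delta_0$ of the initial data. Passing to the limit in (a) gives $f^i=HR_{\al^i}H^{-1}$. The limit vector is within $2\delta_{n+1}$ of $a_{n+1}$ for every $n$, so by (c) no $L_n$ vanishes on it. This is the required linear independence. \qed

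\subsection{Proof of Theorem \ref{ThmExotic}}

Apply Theorem \ref{ThmDeform} to an arbitrary homeomorphism $H_0\colon\T^d\to M$ and to $a^1=\cdots=a^\ell=0$. We get commuting topological translations $f^1,\ldots,f^\ell$ as close to the identity as we wish. By conclusion (2), every nontrivial integer combination of $\al^1,\ldots,\al^\ell$ is nonresonant. \qed

\subsection{Proof of Theorem \ref{ThmMain} and Corollary \ref{CorFK}}

The initial map is a deck transformation, as in the example that opens the paper.

\begin{Lm}\label{LmDeck}
Let $N$ be an exotic torus of dimension $d\geq 5$. Let $\hat N\to N$ be a finite cyclic covering such that $\hat N$ is diffeomorphic to $\T^d$. Then a generator $f_0$ of the deck group is not smoothly isotopic to the identity.
\end{Lm}

\begin{proof}
Let $q$ be the order of $f_0$. The mapping torus of $f_0$ is
$$V=(\hat N\times\R/q\Z)\big/\bigl((z,t)\sim(f_0(z),t+1)\bigr).$$
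Projection to the first factor makes $V$ a smooth principal circle bundle over $N$, with structure group reduced to $\Z/q\Z$. Its Euler class is therefore torsion. Since $H^2(N;\Z)$ is torsion free, $V$ is diffeomorphic to $N\times\T^1$.

Suppose that $f_0$ is smoothly isotopic to the identity. Then $V$ is also diffeomorphic to $\T^{d+1}$. Every connected infinite cyclic covering space of $\T^{d+1}$ is diffeomorphic to $\T^d\times\R$, so $N\times\R$ is diffeomorphic to $\T^d\times\R$. For large $t$, the image of $N\times\{0\}$ and the hypersurface $\T^d\times\{t\}$ then bound a smooth $h$-cobordism. The Whitehead group of $\Z^d$ is zero \cite{BHS}, so the $s$-cobordism theorem shows that $N$ is diffeomorphic to $\T^d$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmMain}]
Since exotic tori exist in dimension $d$, there is a $\Z^d$-smoothing $\cS$ for which $(\R^d,\cS)/\Z^d$ is exotic. By Lemma \ref{LmCover}(2) and Theorem \ref{ThmKS}(1), the manifold $(\R^d,\cS)/n\Z^d$ is diffeomorphic to $\T^d$ for some $n$. Join $\Z^d$ to $n\Z^d$ by a finite decreasing chain of lattices with cyclic quotients. The chain contains consecutive terms $\Lambda\supset\Lambda'$ such that $N=(\R^d,\cS)/\Lambda$ is exotic and $\hat N=(\R^d,\cS)/\Lambda'$ is diffeomorphic to $\T^d$.

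A generator $f_0$ of the deck group of $\hat N\to N$ is the translation by an element of $\Lambda$. A linear identification of $\R^d/\Lambda'$ with $\R^d/\Z^d$ is a homeomorphism that conjugates it to a rational translation. Identifying $\hat N$ smoothly with the standard torus, we thus regard $f_0\in\Diff^\infty(\T^d)$ as a topological translation of some finite order $q$. By Lemma \ref{LmDeck}, it is not smoothly isotopic to the identity.

Isotopy classes are open in $\Diff^\infty(\T^d)$. Hence Theorem \ref{ThmDeform}, with $\ell=1$, gives a diffeomorphism $f=HR_\al H^{-1}$ that is smoothly isotopic to $f_0$, with $\al$ nonresonant. Let $L\in\mathrm{GL}(d,\Z)$ be the automorphism homotopic to $H$. Replacing $H$ by $HL^{-1}$ and $\al$ by $L\al$, we may assume that $H$ is homotopic to the identity.

For every $j\in\Z$, the iterate $f^{1+jq}=HR_{(1+jq)\al}H^{-1}$ is smoothly isotopic to $f_0^{1+jq}=f_0$. The vectors $(1+jq)\al$ with $j\geq0$ are nonresonant. They are dense in $\T^d$, since they form a forward orbit of the minimal translation $R_{q\al}$.
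\end{proof}

\begin{proof}[Proof of Corollary \ref{CorFK}]
The identity component of $\Diff^1(\T^d)$ is an open and closed normal subgroup, and it contains all translations. A $C^1$ isotopy between smooth diffeomorphisms can be replaced by a smooth one, so this subgroup does not contain $f$. Consequently the $C^1$ closure of the set of $C^1$ conjugates of translations lies inside the subgroup, while the $C^1$ closure of the conjugacy class of $f$ lies in its complement.
\end{proof}

\appendix

\section{Approximation of loops of diffeomorphisms}\label{AppLoops}

This appendix supplies the proofs of Lemmas \ref{LmFrag} and \ref{LmDense}, in the notation of Section \ref{SMonodromy}. The first is the usual fragmentation argument (see \cite[Chapter 2]{Ba}), carried out with a parameter.

\begin{proof}[Proof of Lemma \ref{LmFrag}]
Fix a Riemannian metric on $F$ and a partition of unity $\chi_1,\ldots,\chi_s$, where $\chi_i$ has compact support in a ball $B_i$. Lift both to $\R^k$, and let $\mathrm{Exp}$ be the Riemannian exponential map. By subdividing a smooth null-homotopy, we write the given loop as a product of loops that are as $C^1$ close to the identity as we wish. It is enough to treat one such factor $P$.

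Write $P(\theta)(y)=\mathrm{Exp}_y(Z_\theta(y))$, with $Z_\theta$ a $C^1$ small vector field. For $0\leq t\leq1$, the formula
$$S_{i,t}(\theta)(y)=\mathrm{Exp}_y\bigl((\chi_1+\cdots+\chi_{i-1}+t\chi_i)(y)\,Z_\theta(y)\bigr)$$
defines a loop. We have $S_{1,0}=\id$, $S_{i,1}=S_{i+1,0}$ and $S_{s,1}=P$, so
$$P=(S_{1,0}^{-1}S_{1,1})\cdots(S_{s,0}^{-1}S_{s,1}).$$
The homotopy $t\mapsto S_{i,0}^{-1}S_{i,t}$ is supported in the support of $\chi_i$. Hence the $i$th factor is a $B_i$-loop.
\end{proof}

\begin{proof}[Proof of Lemma \ref{LmDense}]
In the Fr\'echet space of smooth vector fields on $F$ supported in $\bar B$, let $\cI$ be the closed linear span of the fields $c_*X$, $c\in G_B^0$.

\medskip
{\bf Step 1: $\cI$ contains every field with compact support in $B$.}

The space $\cI$ is closed and invariant under $G_B^0$. Differentiating along flows, we get $[\cI,Y]\subset\cI$ for every field $Y$ with compact support in $B$. Choose a flow box $U\subset B$, with coordinates in which $X=\partial_1$. Let $Z=\sum_iZ_i\partial_i$ have compact support in $U$. Let $Y$ have compact support in $U$ and equal $\frac12y_1^2\partial_1$ near the support of $Z$. Then $\cI$ contains
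$$[X,y_1Z]-[[X,Y],Z]=\bigl(Z+y_1[\partial_1,Z]\bigr)-\bigl(y_1[\partial_1,Z]-Z_1\partial_1\bigr)=Z+Z_1\partial_1.$$
Every field with compact support in $U$ has this form. Since $G_B^0$ acts transitively on $B$, a partition of unity gives the assertion.

\medskip
{\bf Step 2: the product formula.}

Let $P$ be a $B$-loop. Viewed as a diffeomorphism of $\R/\Z\times F$, it is the time-one map of a smooth time-dependent field $Y_t(\theta)$ that is tangent to the second factor and has compact support in $\R/\Z\times B$. Approximate this field by Fej\'er sums in $\theta$ and Bernstein polynomials in $t$. The coefficients are fields with compact support in $B$, so Step 1 applies to them. It follows that $Y_t$ is a limit, in the $C^\infty$ topology on $\R/\Z\times F$ and uniformly in $t$, of finite sums
$$\sum_iu_i(t,\theta)\,(c_i)_*X,\qquad c_i\in G_B^0,\quad u_i\text{ smooth}.$$
The time-one maps of these sums converge to $P$. For one such sum, the time-one map is the limit as $N\to\infty$ of
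$$W_{N-1}\cdots W_1W_0,\qquad W_j(\theta)=\prod_ic_i\,\exp\Bigl(\frac1N\,u_i\Bigl(\frac jN,\theta\Bigr)X\Bigr)\,c_i^{-1}.$$
This is the Lie--Trotter formula, that is, the convergence of a consistent one-step scheme for an ordinary differential equation. Applying the same statement to the prolongations of the fields to $r$-jets shows that the convergence holds in $C^r$ for every $r$. Each $W_j$ is a product of elementary loops, and the lemma follows.
\end{proof}

\end{document}
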